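# Anderson localization for all time in the weakly nonlinear random Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a prescribed, exponentially decaying wave packet remains exponentially localized for all time under the random nonlinear Schrödinger flow on $\mathbb Z^d$, with probability tending to one as the nonlinearity tends to zero. This holds at every disorder for $d=1$, and at large disorder for every $d$. The main new tool is a transversality theorem for arbitrary linear combinations of Anderson eigenvalues.

## 1. The result

Let $H=\epsilon\Delta+V$ on $\ell^2(\mathbb Z^d)$. Here $\epsilon>0$, $\Delta$ is the adjacency operator, and the values $v_x$ of $V$ are independent and uniform on $[0,1]$. For an integer $p\ge1$ consider
$$i\partial_tu=Hu+\delta|u|^{2p}u,\qquad u(0)=u_0.\tag{1.1}$$
Solutions are global, by conservation of the $\ell^2$ norm. Bourgain and Wang's paper on quasi-periodic forcing is motivated by the question whether Anderson localization survives in (1.1): does an initially localized packet stay localized forever?

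Write $|x|$ for the sup norm and $e_x$ for the standard basis. We assume that the linear model is localized:
$$\mathbb E\sup_t|\langle e_x,e^{-itH}e_y\rangle|\le Ce^{-4\gamma|x-y|}\quad\text{for some }\gamma>0.\tag{L}$$
This holds for all $\epsilon$ if $d=1$ (Kunz–Souillard 1980), and for small $\epsilon$ in every dimension (Aizenman 1994). Under (L) the spectrum is almost surely pure point, and it is simple (Simon 1994). Let $(\lambda_j,\psi_j)$ be the real normalized eigenpairs, called *modes*. The *center* $x_j$ is the lexicographically first maximizer of $|\psi_j|$.

**Theorem 1.** Assume (L), fix $b>0$, and put $a=\min(b,\gamma)/10$. There are increasing events $\mathcal G_K$ with $\mathbb P(\mathcal G_K)\to1$, and constants $C_K,\delta_K>0$, with the following property.

Let $|u_0(x)|\le e^{-b|x|}$ and $0<|\delta|<\delta_K$. For all $v\in\mathcal G_K$ outside an event of probability at most $\exp(-\sqrt{\log(1/|\delta|)})$, the solution of (1.1) satisfies:

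1. $\sup_{t\in\mathbb R}|u(t,x)|\le C_Ke^{-a|x|/2}$ for all $x$.
2. The map $t\mapsto u(t)\in\ell^2$ is almost periodic.
3. $\sup_t\big||\langle\psi_j,u(t)\rangle|-|\langle\psi_j,u_0\rangle|\big|\le|\delta|^{1/6}e^{-a|x_j|/2}$ for all $j$.

The size of $u_0$ can be absorbed in $\delta$. Thus for every exponentially decaying datum, such as $u_0=e_0$, all spatial moments stay bounded forever with probability tending to $1$ as $\delta\to0$.

**Corollary 2.** Fix any probability distribution on the data $|u_0(x)|\le e^{-b|x|}$, and independently draw $\delta$ uniformly from $[-r,r]$. For almost every fixed potential, the probability that the solution is almost periodic and exponentially localized uniformly in time tends to $1$ as $r\to0$.

The exceptional event in Theorem 1 depends on $u_0$ and $\delta$. I make no claim about solutions on that event, or about large $\delta$.

### Previous results

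The best results known to me, cited from memory, are of three kinds.

* **Special solutions.** Fröhlich–Spencer–Wayne (1986) and Pöschel (1990) constructed almost periodic solutions for models with a diagonal linear part. For (1.1), Albanese–Fröhlich–Spencer (1988) constructed periodic solutions. Bourgain–Wang (2008) constructed quasi-periodic solutions at large disorder, and Liu–Wang (2024) did so at arbitrary disorder for $d=1$. The initial datum is an output of these constructions.
* **Finite times.** For the Cauchy problem with $d=1$ and small $\epsilon,\delta$, Wang–Zhang (2009) proved localization up to any inverse power of $\epsilon+|\delta|$. Cong–Shi–Zhang (2021) lengthened the time, and Cong–Shi–Wu treated $\mathbb Z^d$.
* **Weaker bounds for all time.** Bourgain–Wang (2007) bounded the spreading by a small power of $t$ when the nonlinear coupling decays in space. De Roeck–Giacomin–Hannani–Huveneers (2025) showed, for disordered chains, that the maximum of the packet decays more slowly than any power.

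To my knowledge, Theorem 1 is the first proof of localization for all time for the Cauchy problem (1.1), even for $d=1$, small $\epsilon$ and $u_0=e_0$. This behavior was predicted on heuristic and numerical grounds by Johansson–Kopidakis–Aubry (2010).

### Method

A prescribed datum typically excites every mode. We must therefore control all divisors $\sum k_j\lambda_j$, together with their nonlinear corrections. The eigenvalues are dependent, and the derivative $\sum k_j\psi_j(x)^2$ in $v_x$ can cancel. Fishman–Krivolapov–Soffer emphasized the problem of estimating such combinations.

Section 3 shows that some *higher* derivative in some $v_x$ is never too small. High derivatives detect nearby avoided crossings. If they were all small, $k$ would take nearly equal values on nearby energy levels. It would then be nearly constant in a large box, and the first derivative would be large.

Section 4 gives a KAM scheme of Arnold's type that follows the initial point. Adding modes shell by shell is an idea of Fröhlich–Spencer–Wayne. Weighted Fourier indices appear in Pöschel's work and in Bourgain (2005). Nondegeneracy through higher derivatives goes back to Pyartli and Rüssmann.

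### Standard tools and conventions

Let $H_\Lambda$ be the restriction of $H$ to a finite set $\Lambda$. We use the following published estimates.

* **Spectral averaging and Wegner's bound.** For Borel $X$, $\int\langle e_y,1_X(H_\Lambda)e_y\rangle\,dv_y\le|X|$. Hence $\mathbb E\operatorname{tr}1_X(H_\Lambda)\le|X||\Lambda|$.
* **Minami's bound** (extended by Graf–Vaghi and Bellissard–Hislop–Stolz, 2007). For intervals $I$, $\mathbb P(\operatorname{tr}1_I(H_\Lambda)\ge n)\le(\pi|I||\Lambda|)^n/n!$. In particular, two eigenvalues lie within $\eta$ of each other with probability at most $C\eta|\Lambda|^2$.

Put $\Lambda_r(y)=\{x:|x-y|\le r\}$, $\Lambda_r=\Lambda_r(0)$, $E_-=-2d\epsilon$ and $E_+=1+2d\epsilon$. Constants $c,C>0$ may change from line to line and depend on the model, $b$ and $K$. All scales are large in terms of these. Modes can be enumerated measurably, by center and then by eigenvalue, so the events below are measurable.

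## 2. Almost sure properties of the linear operator

### 2.1 Localization, matching and weights

Almost surely there is $K$ such that
$$|\psi_j(x)|\le K(1+|x_j|)^de^{-\gamma|x-x_j|},\tag{2.1}$$
$$\text{the eigenvalues of }H_{\Lambda_M}\text{ are }M^{-4d}\text{-separated for all integers }M\ge K.\tag{2.2}$$
For (2.1), time averaging gives $\psi_j(x)^2\le|\psi_j(x)\psi_j(x_j)|\le\sup_t|\langle e_x,e^{-itH}e_{x_j}\rangle|$. By (L), the sum
$$\sum_{x,y}(1+|y|)^{-d-1}e^{2\gamma|x-y|}\sup_t|\langle e_x,e^{-itH}e_y\rangle|$$
has finite expectation. Property (2.2) follows from Minami's bound and Borel–Cantelli.

For $|y|\le CR$ and $r\ge\log^2R$, (2.1) and orthonormality give three facts that we use freely:

* A mode centered at $y$ has norm at most $e^{-cr}$ outside $\Lambda_r(y)$.
* At most $Cr^d$ modes are centered in $\Lambda_r(y)$.
* $\sum_{|x_j-y|\ge r}\psi_j(y)^2\le e^{-cr}$.

A mode with $|x_j|\le M/2$ is therefore an approximate eigenvector of $H_{\Lambda_M}$. By (2.2) it is *matched* with a unique eigenpair of that matrix:
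$$|\lambda_j^M-\lambda_j|+\|\psi_j^M-\psi_j\|\le e^{-cM}.\tag{2.3}$$
Distinct modes have distinct matches. By completeness, the unmatched eigenvectors have total squared norm at most $e^{-cM}$ on $\Lambda_{M/4}$. It also follows that
$$|\lambda_i-\lambda_j|\ge R^{-C}\qquad(i\ne j,\ |x_i|,|x_j|\le R).\tag{2.4}$$

We need integer weights that are stable under perturbation. Let $\bar w_j=\sum_x|x|\psi_j(x)^2$. Almost surely $\sum_j(1+|x_j|)^{-2d}<\infty$. By Borel–Cantelli and Fubini, there is a deterministic $\vartheta\in(0,1)$ such that almost surely, for some $K$,
$$\operatorname{dist}(\bar w_j+\vartheta,\mathbb Z)\ge K^{-1}(1+|x_j|)^{-2d}\quad\text{for all }j.\tag{2.5}$$
Put $w_j=\lceil\bar w_j+\vartheta\rceil\ge1$. Then $|w_j-|x_j||\le C\log(2+|x_j|)$ and $\#\{j:w_j\le r\}\le Cr^d$.

For finitely supported integer vectors let $|k|_w=\sum w_j|k_j|$. Summation by parts gives the first bound below, and the choice $\sigma=N^{-1/(d+1)}$ gives the second:
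$$\sum_ke^{-\sigma|k|_w}=\prod_j\coth\frac{\sigma w_j}2\le e^{C\sigma^{-d}},\qquad\#\{|k|_w\le N\}\le e^{CN^{d/(d+1)}}.\tag{2.6}$$

### 2.2 Green's functions are not too small

**Lemma 3.** Let $\Lambda$ be a box, $G(E)=(E-H_\Lambda)^{-1}$, $x,y\in\Lambda$, $E,E'\in[E_-,E_+]$ and $0<\eta<1/2$. Outside an event of probability $C|\Lambda|\eta$,
$$\|G(E)\|\le\eta^{-1},\qquad|G_{xy}(E)|\ge\eta^{C(1+|x-y|)},\qquad|G_{xx}(E)-G_{xx}(E')|\ge\eta^C|E-E'|.$$

*Proof.* Suppose a polynomial $P$ has degree at most $\nu$ in each of $n$ variables $v_z$, and the coefficient of $\prod v_z^\nu$ is $c_0$. Then
$$\mathbb P(|P|<|c_0|\eta^{\nu n})\le2\nu n\eta.\tag{2.7}$$
Indeed, the last variable is $\eta$-far from the roots except with probability $2\nu\eta$, and one inducts on the leading coefficient.

The first claim is Wegner's bound. For the second, let $\pi$ be a shortest lattice path from $x$ to $y$. Let $\partial$ be its set of neighbors in $\Lambda\setminus\pi$, and let $U=\pi\cup\partial$. The $U\times U$ block of $G(E)$ is the inverse of a Schur complement $E-H_U-\Sigma(E)$. Here $\Sigma$ is supported on $\partial\times\partial$ and does not depend on $v|_U$.

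By Wegner's bound on $\Lambda\setminus U$ we may assume $\|\Sigma\|\le C/\eta$ at both energies. The determinant $D(E)$ of the Schur complement then satisfies $|D|\le\eta^{-C|U|}$. Its $(x,y)$ cofactor $N(E)$ is affine in each $v_z$, $z\in\partial$. The top coefficient is, up to sign, the corner cofactor of the tridiagonal matrix $E-H_\pi$, namely $\epsilon^{|\pi|-1}$. Apply (2.7).

For the last claim take $\pi=\{x\}$. Then $N(E)D(E')-N(E')D(E)$ has degree at most two in each $v_z$, $z\in\partial$, with top coefficient $E'-E$. Apply (2.7) again. ∎

### 2.3 Five finer properties

For a large integer $R$ put
$$\ell=\lceil\log^2R\rceil,\quad A=R^{1/(200d)},\quad A_1=A^{1/(100d)},\quad h=A^{-d+1/10},\quad\rho=A^{-d+1/5},$$
$$q_0=\lceil(\log\log R)^2\rceil,\qquad\theta=q_0^{-d-2}.$$
Call $[E_-+\theta,E_+-\theta]$ the *bulk*. Modes with eigenvalue outside it are *edge modes*.

A *probe* is a pair $(x,j)$ such that $\psi_j(x)^2\ge A^{-1/50}$ and the eigenvalues of the modes centered in $\Lambda_{A_1}(x)$ are $10\rho$-separated.

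**Proposition 4.** There is a deterministic $C$ such that almost surely, for all large $R$ and all $y\in\Lambda_{2R}$, the following hold.

(a) If $|x_j|\le2R$, then $|\psi_j(y)|\ge R^{-C(1+|y-x_j|)}$.

(b) As $i$ ranges over modes with $|x_i|\le2R$ and $|x_i-y|\ge3\ell$, the numbers
$$\sum_{|x_l-y|\le\ell}\frac{\psi_l(y)^2}{\lambda_i-\lambda_l}$$
are at distance at least $R^{-C}$ from each other and from $0$.

(c) If $\ell\le r\le R$ and $I$ is an interval of length $5\rho$, at most $C(\rho r^d+\log R)$ modes centered in $\Lambda_r(y)$ have eigenvalue in $I$.

(d) At most $\ell^{d+1}$ edge modes are centered within distance $\ell^{2d+8}$ of $y$.

(e) For every bulk energy $E$ there is a probe $(x,j)$ with $|x-y|\le A$ and $|\lambda_j-E|\le h$.

*Proof.* In each part we exclude events whose probabilities are summable in $R$.

**(a)** Work in $\Lambda=\Lambda_{R^2}$ with $\eta=R^{-20d}$, and fix $x,y$. The ratio $\Gamma(E)=G_{yx}(E)/G_{xx}(E)$ is a rational function that does not depend on $v_x$. It equals $\psi(y)/\psi(x)$ for an eigenvector with eigenvalue $E\notin\sigma(H_{\Lambda\setminus\{x\}})$.

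Let $X$ consist of that finite spectrum and of the $E\in[E_-,E_+]$ with $|\Gamma(E)|<\eta^{C(1+|x-y|)+1}$. Lemma 3 gives $\mathbb E|X|\le C|\Lambda|\eta$. By spectral averaging in $v_x$, the probability that an eigenvector with $\psi(x)^2\ge1/R$ has its eigenvalue in $X$ is at most $CR|\Lambda|\eta$.

Sum over $x,y$. Since $\psi_j(x_j)^2\ge c\ell^{-d}$, the claim follows from (2.3), whose error $e^{-cR^2}$ is negligible.

**(b)** Let $\Lambda=\Lambda_{2\ell}(y)$. The eigenvalues of $H_{\Lambda_{3R}\setminus\Lambda}$ are independent of $v|_\Lambda$. We may therefore assume the conclusions of Lemma 3 for $G_{yy}$ in $\Lambda$, with $\eta=R^{-20d}$, at all pairs of these eigenvalues.

Each $\lambda_i$ in (b) is within $e^{-c\ell}$ of such an eigenvalue $E$. For $|x_l-y|\le\ell$ we have
$$(E-H_\Lambda)1_\Lambda\psi_l=(\lambda_i-\lambda_l)1_\Lambda\psi_l+O(e^{-c\ell}),\qquad e_y=\sum_{|x_l-y|\le\ell}\psi_l(y)1_\Lambda\psi_l+O(e^{-c\ell}).$$
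By (2.4) and the bound on $\|G\|$, the sum in (b) equals $G_{yy}(E)+O(e^{-c\ell})$. Lemma 3 and (2.4) give the claim.

**(c)** Restrict the modes in question to $\Lambda_{2r}(y)$. They remain linearly independent. On their span $\|(H_{\Lambda_{2r}(y)}-E)f\|\le3\rho\|f\|$, where $E$ is the midpoint of $I$. So this box has at least as many eigenvalues in $[E-3\rho,E+3\rho]$. Apply Minami's bound with $n\ge C(\rho r^d+\log R)$, and sum over boxes and over a grid of intervals of length $8\rho$.

**(d)** Tile $\mathbb Z^d$ by cubes of side $q_0$. Call a cube bad if all its $v_x$ lie on one side of $1/2$. This has probability $2^{1-q_0^d}$. We have
$$\langle\psi,(H-E_-)\psi\rangle=\epsilon\sum_{\text{edges }xx'}(\psi(x)+\psi(x'))^2+\sum_xv_x\psi(x)^2.$$
In a cube that is not bad, join each site to a site with $v\ge1/2$. Cauchy–Schwarz bounds the mass of $\psi$ in the cube by $Cq_0^{d+1}$ times the cube's contribution to this form. The same argument applies to $E_+-H$.

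An edge mode therefore has at least half its mass on bad cubes, so it is centered within $\ell$ of one. The probability of $\log R$ or more bad cubes within distance $2\ell^{2d+8}$ of $y$ is at most $(\ell^C2^{-q_0^d})^{\log R}$. This is smaller than any power of $1/R$. Otherwise there are at most $C\ell^d\log R\le\ell^{d+1}$ edge modes.

**(e)** We adapt Wegner's lower bound on the density of states. Let $\Lambda$ be a box of radius $\lceil3A_1\rceil$, and put $\eta=1/|\Lambda|\asymp A^{-1/100}$. Let $Q$ be the concentric box of radius $q=\lceil\theta^{-d-1}\rceil$, and let $I=[E-\eta/2,E+\eta/2]$.

Fix the potential outside $Q$. Put $v|_Q=\xi+s\mathbf1$, where $\xi\in[0,\theta/8]^Q$ and $s$ increases from $\theta/8$ to $1-\theta/4$. Decoupling $Q$ is a perturbation of rank $O(q^{d-1})$. Hence the number of eigenvalues of $H_\Lambda$ that cross a given $E'\in I$ is at least
$$\#\{\text{eigenvalues of }\epsilon\Delta_Q\text{ in }(E'-1+\theta/4,E'-\theta/4]\}-Cq^{d-1}\ge c(\theta q)^d-Cq^{d-1}\ge1.$$
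Here we used that this interval meets $[-2d\epsilon,2d\epsilon]$ in length at least $\theta/2$, and that the free eigenvalues are $2\epsilon\sum_i\cos\frac{\pi n_i}{2q+2}$.

First-order perturbation theory now gives $\int\operatorname{tr}(1_Q1_I(H_\Lambda))\,ds\ge\eta$. Integrating over $\xi$ and the remaining variables,
$$\int_{[\eta,1-\eta]^\Lambda}\operatorname{tr}(1_Q1_I(H_\Lambda))\,dv\ge c(\theta/8)^{|Q|}\eta=\eta A^{-o(1)}.$$

The integrand is at most $|Q|=A^{o(1)}$. By Wegner's bound, eigenvectors with $\max_Q\psi^2<2A^{-1/50}$ contribute at most $\eta A^{-1/100+o(1)}$. By Minami's bound, the spectrum fails to be $20\rho$-separated with probability at most $CA^{-0.78}$. So there is a set $\mathcal Y\subset[\eta,1-\eta]^\Lambda$, of measure at least $\eta A^{-o(1)}$, on which:

* the spectrum of $H_\Lambda$ is $20\rho$-separated;
* some eigenvector with $\max_Q\psi^2\ge2A^{-1/50}$ has its eigenvalue in $I$.

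Let $\mathcal Z\subset[0,1]^\Lambda$ be the event described by these two conditions with $I$ replaced by $[E-h/2,E+h/2]$. Each $v\in\mathcal Y$ satisfies $v+s\mathbf1\in\mathcal Z$ for a set of $s\in[-\eta,\eta]$ of measure at least $h$. Fubini gives $2\eta|\mathcal Z|\ge h|\mathcal Y|$, so $|\mathcal Z|\ge hA^{-o(1)}$.

There are $cA^{d-1/100}$ disjoint such boxes in $\Lambda_A(y)$. All of them fail with probability at most $\exp(-A^{0.08})$. Sum over $y$ and over a grid of bulk energies of mesh $h/4$.

In a successful box, let $x\in Q$ be the distinguished site. The modes centered in $\Lambda_{A_1}(x)$ are $e^{-cA_1}$-close to distinct eigenpairs of $H_\Lambda$. They carry all but $e^{-cA_1}$ of the weight at $x$. So one of them matches the distinguished eigenvector, and it gives the probe. ∎

Let $\mathcal G_K$ be the event that the spectrum is simple and pure point, that (2.1), (2.2) and (2.5) hold, and that (a)–(e) hold for all $R\ge K$. Then $\mathbb P(\mathcal G_K)\to1$. **From now on $K$ is fixed and $v\in\mathcal G_K$.**

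## 3. Transversality

Let $\lambda_j^M(\tau;x)$ be the analytic continuation of $\lambda_j^M$ when $v_x$ is replaced by $v_x+\tau$. Write $[\tau^m]$ for the $m$-th Taylor coefficient at $0$.

**Proposition 5.** Let $R_0$ be a sufficiently large integer, $L\ge R_0$ and $M=\lceil L^2\rceil$. Let $k\neq0$ be any real vector supported on $\{w_j\le L\}$. Let $j_*$ maximize $|k_j|e^{-\sqrt{w_j+R_0}}$, and put $R=w_{j_*}+R_0$ and $A=R^{1/(200d)}$. Then there are $x\in\Lambda_{2R}$ and $1\le m\le A^2$ with
$$\Big|[\tau^m]\sum_jk_j\lambda_j^M(\tau;x)\Big|\ge|k_{j_*}|e^{-A^2}.$$

*Proof.* Normalize $k_{j_*}=1$ and put $y=x_{j_*}$. Then $|y|\le3R/2$, and maximality gives
$$|k_i|\le2e^{|x_i-y|/\sqrt R}.\tag{3.1}$$
Suppose that the conclusion fails for every $x\in\Lambda_A(y)$ and every $1\le m\le A^2$.

In this proof $(\lambda_i,\psi_i)$ denote the eigenpairs of $H_{\Lambda_M}$. For matched pairs this changes the quantities in Proposition 4 by $O(e^{-cR^2})$, which is negligible throughout. We keep the original labels "bulk" and "edge".

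**Step 1: residues and truncation.** Fix $x\in\Lambda_A(y)$. Put $\alpha_i=\psi_i(x)^2$ and $r_i=|x_i-x|$. For unmatched pairs put $r_i=M$ and $k_i=0$.

Let $\tilde G(z)=\sum_i\alpha_i/(z-\lambda_i)$. The perturbation multiplies the characteristic polynomial by $1-\tau\tilde G(z)$. The argument principle therefore gives
$$[\tau^m]\lambda_j^M(\tau;x)=\tfrac1m\operatorname{Res}_{\lambda_j}\tilde G^m.$$

For $\ell^2\le s\le A^{3/2}$ and a polynomial $Q$, define
$$T=\{i:r_i\le s\ell\},\qquad G(z)=\sum_{i\in T}\frac{\alpha_i}{z-\lambda_i},\qquad\mathcal L(Q)=\sum_{i\in T}k_i\operatorname{Res}_{\lambda_i}Q(G).$$
On $T$ we have $|k_i|\le3$, and $|T|\le R^{1/2}$.

Expand $\tilde G^m$ as a sum over $m$-tuples of indices. The tuples whose largest $r_i$ equals $r>s\ell$ have total weight at most $me^{-cr}$. The distinct poles in such a tuple are $(R+r)^{-C}$-separated. By (3.1), the truncation changes $\sum_ik_i\operatorname{Res}_{\lambda_i}\tilde G^m$ by at most
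$$\sum_{r>s\ell}Cm^2e^{-cr+r/\sqrt R}(R+r)^{Cm}\le e^{-cs\ell}\qquad(m\le s).$$
Our assumption thus gives
$$|\mathcal L(X^m)|\le e^{-cs\ell}\qquad(1\le m\le s).\tag{3.2}$$

For $i\in T$ with $r_i>\ell$, put $g_i=\sum_{l\in T\setminus\{i\}}\alpha_l/(\lambda_i-\lambda_l)$. Then $0<\alpha_i\le e^{-cr_i}$, $|g_i|\le R^C$, and
$$|G(z)-g_i|\le R^C\sqrt{\alpha_i}\quad\text{on the circle }|z-\lambda_i|=\sqrt{\alpha_i}.\tag{3.3}$$
This circle encloses no other pole. By Proposition 4(b), the $g_i$ with $r_i\ge3\ell$ are $R^{-C}$-separated from each other and from $0$.

**Step 2: a polynomial that isolates one residue.**

*Claim.* Suppose that $i_0\in W\subset T$, that $r_i\ge3\ell$ on $W$, and that
$$\sum_{i\in W}\frac1{r_i}\le\frac1\ell,\qquad|W|\le\frac s\ell,\qquad r_{i_0}\le\frac s\ell.\tag{3.4}$$
Then there is a polynomial $Q$ divisible by $X^2$, of degree at most $s$ and with sum of absolute coefficients at most $e^s$, such that $\operatorname{Res}_{\lambda_{i_0}}Q(G)=1$ and each of the following is at most $e^{-s/\ell}$:

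* $|\operatorname{Res}_{\lambda_i}Q(G)|$ for $i\in W\setminus\{i_0\}$;
* $|Q(X)|$ for $|X|\le A^{-1/20}|g_{i_0}|$;
* $|\mathcal L(Q)|$.

To prove this, write $g=g_{i_0}$ and $n=\lceil s\ell^{-3/4}\rceil$, and set
$$Q_0(X)=(X-g)\Big(\frac Xg\Big)^n\prod_{i\in W\setminus\{i_0\}}\Big(\frac{X-g_i}{g-g_i}\Big)^{\lceil s/r_i\rceil}.$$
The last product has degree at most $2s/\ell$. So $\deg Q_0\le2n$, and the sum of its absolute coefficients is at most $R^{Cn}\le\exp(Cs\ell^{-1/4})$.

On the circle (3.3) for $i_0$ we have $Q_0(G)=(G-g)(1+O(R^C\sqrt{\alpha_{i_0}}))$. The residue there is $\alpha_{i_0}(1+o(1))$. By Proposition 4(a), its modulus is at least $\exp(-Cs\ell^{-1/2})$.

On the circle for another $i\in W$, the zero at $g_i$ gives $|Q_0(G)|\le R^{Cn}e^{-cs}$. For $|X|\le A^{-1/20}|g|$ we have
$$|Q_0(X)|\le R^{Cs/\ell}A^{-n/20}\le\exp(-cs\ell^{-1/4}).$$
Divide $Q_0$ by the residue at $\lambda_{i_0}$ and use (3.2). The claim follows.

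**Step 3: $k$ is nearly constant on the bulk.** Let $(x,j)$ be a probe with $|x-y|\le A$. We show that
$$|k_{i_0}-k_j|\le e^{-A}\quad\text{if }r_{i_0}\le3A\text{ and }|\lambda_{i_0}-\lambda_j|\le4h.\tag{3.5}$$
Assume $i_0\ne j$ and take $s=A\ell^2$. Call $l$ a *core* mode if $r_l\le\ell$. The mode $j$ is a core mode.

Around each core eigenvalue $\lambda_l$ choose a circle $\Gamma_l$, with radius in $[\rho,2\rho]$, at distance at least $1/R$ from all poles of $G$. This is possible because $|T|\ll\rho R$. Since $(x,j)$ is a probe, the discs are disjoint, and $|G|\le2/\rho$ on the circles.

Let $W$ be the set of non-core modes of $T$ with eigenvalue inside a circle. For $i\in W$ let $\Gamma_{l(i)}$ be that circle. Then $i_0\in W$, $l(i_0)=j$, and $r_i>A_1$ on $W$.

By Proposition 4(c), at most $C\ell^d(\rho r^d+\log R)$ modes of $W$ have $r_i\le r$. Summing over dyadic $r$ gives
$$\sum_W\frac1{r_i}\le\ell^C(\rho A^{d-1}+A_1^{-1}),\qquad|W|\le\ell^CA^{1/5}.$$
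So (3.4) holds. Moreover $|g_{i_0}|\ge\alpha_j/(4h)-2/\rho\ge cA^{0.08}/\rho$, and hence $2/\rho\le A^{-1/20}|g_{i_0}|$.

For the polynomial of Step 2, the residue theorem gives
$$\mathcal L(Q)=\sum_{l\text{ core}}\frac{k_l}{2\pi i}\oint_{\Gamma_l}Q(G)\,dz+\sum_{i\in W}(k_i-k_{l(i)})\operatorname{Res}_{\lambda_i}Q(G)+\sum_{i\text{ outside}}k_i\operatorname{Res}_{\lambda_i}Q(G).$$
The last sum is over modes outside all the discs. For these, $|G|\le2/\rho$ on the small circle (3.3). Thus the left side, and every term on the right except $k_{i_0}-k_j$, is $O(e^{-A\ell})$. This proves (3.5).

Now take a grid of mesh at most $h$ in the bulk, with $O(1/h)$ points. Choose a probe for each grid point by Proposition 4(e). Estimate (3.5) links consecutive probes. It also links every bulk mode centered in $\Lambda_A(y)$ to some probe. Hence there is $\bar k\in[-3,3]$ with
$$|k_i-\bar k|\le e^{-A/2}\quad\text{for all bulk modes centered in }\Lambda_A(y).\tag{3.6}$$

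**Step 4: the edge modes.** Let $i_0$ be an edge mode with $|x_{i_0}-y|\le\ell$. There is a site $x$ with $|x-y|\le\ell^{2d+4}$ at distance at least $\ell^{d+2}$ from all the centers counted in Proposition 4(d). Indeed, they exclude at most $3\ell^{2d+3}$ points of a coordinate line through $y$.

Use this $x$, take $s=\ell^{2d+6}$, and let $W$ be the set of edge modes in $T$. Then (3.4) holds. Let $Q$ be given by Step 2. Since $Q(G(z))=O(z^{-2})$ at infinity, its residues sum to zero. Therefore
$$\mathcal L(Q)=\sum_{i\in T}(k_i-\bar k)\operatorname{Res}_{\lambda_i}Q(G).$$
By (3.6), the bulk modes contribute at most $e^{-A/2}R^{Cs}=o(1)$. Step 2 now gives $k_{i_0}=\bar k+o(1)$.

**Step 5: contradiction.** We have shown that $k_i=\bar k+o(1)$, uniformly over modes centered in $\Lambda_\ell(y)$. Taking $i=j_*$ gives $\bar k=1+o(1)$. By (3.1), the first Taylor coefficient at $x=y$ is then
$$\sum_ik_i\psi_i(y)^2=1+o(1).$$
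This contradicts our assumption. ∎

## 4. A KAM scheme that follows the initial point

Fix $u_0$ and a small $\delta$. Put
$$\beta=\frac1{10d},\qquad L_0=\frac1{4a}\log\frac1{|\delta|},\qquad L_n=1.2^nL_0,\qquad S_n=\{j:w_j\le L_n\},$$
$$\eta_n=e^{-L_n^{1-2\beta}},\qquad s_n=e^{-L_n^{1-\beta}},\qquad\sigma_n=(\log L_n)^{-2},\qquad N_n=L_n\log^3L_n.$$
Let $a_0=a$ and $a_{n+1}=a_n+3\sigma_n$. For small $\delta$ we have $a_n\le1.01a$ for all $n$.

### 4.1 Finite-dimensional data

For $j\in S_n$, let $(\lambda_j^{(n)},\psi_j^{(n)})$ be the matched eigenpair in $\Lambda_M$, where $M=\lceil L_n^2\rceil$.

Fix any site $x$ and add a complex number $\tau$ to $v_x$, with $|\tau|\le L_n^{-40d}$. By (2.2) these pairs continue holomorphically, normalized by $\sum_y\psi(y)^2=1$. Eigenvalues move by at most $|\tau|$, and eigenvectors by at most $L_n^{-30d}$. We claim that
$$|\psi_j^{(n)}(y)|\le L_n^Ce^{-\gamma|y-x_j|}+e^{-cL_n^2},\tag{4.1}$$
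$$|\lambda_j^{(n+1)}-\lambda_j^{(n)}|+\|\psi_j^{(n+1)}-\psi_j^{(n)}\|\le e^{-cL_n^2}\qquad(|\tau|\le L_{n+1}^{-40d}).\tag{4.2}$$

Let $G(z)=(z-H_{\Lambda_M})^{-1}$. The perturbed Riesz projection applied to $\psi_j^M$ is
$$\psi_j^M+\frac1{2\pi i}\oint\frac{\tau\,\psi_j^M(x)\,G(z)e_x}{(z-\lambda_j^M)(1-\tau G_{xx}(z))}\,dz,$$
with the integral over $|z-\lambda_j^M|=M^{-4d}/2$. The integral term is absent if $x\notin\Lambda_M$. If $|x|>M/4$, then $|\psi_j^M(x)|\le e^{-cM}$. Otherwise the eigenvector expansion gives $|G_{yx}(z)|\le M^Ce^{-\gamma|x-y|}+e^{-cM}$. In both cases (4.1) follows.

By (4.1), $\psi_j^{(n)}$ is an eigenvector for the next box up to an error $e^{-cM}$. The rank-one Riesz projection for that box therefore fixes it up to $e^{-cM}$. This gives (4.2).

**Lemma 6.** Suppose $v$ and $v'=v+\tau e_x$ both lie in $\mathcal G_K$, with $|\tau|\le L_n^{-40d}$. Then there is a weight-preserving bijection $S_n(v)\to S_n(v')$ pairing eigenvectors that agree within $o(1)$ up to sign. Under it, for every $l\le n$, the stage-$l$ eigenpairs of $v'$ are exactly the continuations to $\tau$ of those of $v$, up to sign.

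*Proof.* The vector $\psi_j^{(n)}(\tau)$ is a box eigenvector for $v'$, concentrated in $\Lambda_{M/4}$. So it is matched with a mode $j'$ of $v'$. By (2.1) and (2.3), $|\bar w_{j'}(v')-\bar w_j(v)|\le L_n^{-20d}$. By (2.5) the weights agree.

The map $j\mapsto j'$ is injective, and by symmetry it is bijective. At stage $l$, the two vectors to be compared are nearly parallel eigenvectors of the same symmetric matrix with simple spectrum. Hence they agree up to sign. ∎

Use coordinates $Z=(z,\zeta)\in\mathbb C^{S_n}\times\mathbb C^{S_n}$, with the sup norm, and actions $J_j=z_j\zeta_j$. Put $U_nz=\sum_{j\in S_n}z_j\psi_j^{(n)}$ and
$$\mathcal H_n=\lambda^{(n)}\cdot J+\frac\delta{p+1}\sum_y(U_nz)_y^{p+1}(U_n\zeta)_y^{p+1}.$$
Hamilton's equations are $i\dot z=\partial_\zeta\mathcal H_n$ and $i\dot\zeta=-\partial_z\mathcal H_n$.

The initial point $\Xi_n$ has coordinates $z_j=\sum_y\psi_j^{(n)}(y)u_0(y)$ and $\zeta_j=\sum_y\psi_j^{(n)}(y)\overline{u_0(y)}$. By (4.1) they are at most $L_n^Ce^{-5aw_j}$. Fix $B=L_0^{C_*}\ge10$, with $C_*$ large, so that they are at most $\frac B2e^{-2aw_j}$ at the first stage containing $j$. Let $\mathcal P_n$ be the polydisc $|z_j|,|\zeta_j|<Be^{-aw_j}$.

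On $\mathcal P_{n+1}$, up to errors $e^{-cL_n^2}$, (4.1) and (4.2) give
$$|(U_nz)_y|+|(U_{n+1}z)_y|\le L_n^Ce^{-a|y|},\qquad|(U_{n+1}z-U_nz)_y|\le L_n^Ce^{-aL_n-\gamma(L_n-|y|)_+}.$$
The nonlinearity has degree at least four and $\gamma\ge3a$. Hence
$$\Big|\mathcal H_{n+1}-\mathcal H_n-\sum_{j\in S_{n+1}\setminus S_n}\lambda_j^{(n+1)}J_j\Big|\le L_n^Ce^{-4aL_n}\quad\text{on }\mathcal P_{n+1}.\tag{4.3}$$

### 4.2 The iteration

The following construction applies to the data at any fixed admissible $\tau$.

At stage $n$ we have a point $Z_n$ whose $j$-th coordinates are at most $Be^{-1.8aw_j}$. With $I_n=J(Z_n)$, define for $q=0,1,2,3$
$$D_n^q=\{Z:\ |z_j|,|\zeta_j|<Be^{-(a_n+q\sigma_n)w_j},\ \ |J_j-I_{n,j}|<2^{-q}s_n\ \text{ for all }j\in S_n\}.$$
The sets $J(D_n^q)$ are convex. We also have a holomorphic symplectic map $\Psi_n:D_n^0\to\mathcal P_n$ such that
$$\Psi_n(Z_n)=\Xi_n,\qquad\|D\Psi_n-\mathrm{Id}\|\le\tfrac12,\tag{4.4}$$
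$$\mathcal H_n\circ\Psi_n=\lambda^{(n)}\cdot J+\mathcal N_n(J)+P_n,\qquad|P_n|\le e^{-3aL_n},\tag{4.5}$$
$$|\nabla\mathcal N_n(J)-\nabla\mathcal N_n(J')|\le|J-J'|^{1/4}\quad\text{on }J(D_n^0).\tag{4.6}$$
At stage $0$ take $Z_0=\Xi_0$, $\Psi_0=\mathrm{id}$ and $\mathcal N_0=0$. Then (4.5) holds because $|\delta|=e^{-4aL_0}$.

Define the frequency shift and the frequency by
$$\mu^{(n)}=\nabla\mathcal N_n(I_n),\qquad\omega^{(n)}=\lambda^{(n)}+\mu^{(n)}.$$
Extend $\mu^{(n)}$ by zero outside $S_n$.

**Lemma 7.** Suppose that stages $0,\dots,n$ have been constructed, and that $|k\cdot\omega^{(n)}|\ge\eta_n/2$ for all $k\in\mathbb Z^{S_n}$ with $0<|k|_w\le N_n$. Then stage $n+1$ can be constructed, with $\Psi_{n+1}=(\Psi_n\circ\Phi_n)\times\mathrm{id}$ and
$$|\Phi_n-\mathrm{id}|,\ \big|Z_{n+1}|_{S_n}-Z_n\big|\le e^{-1.8aL_n},\qquad|\mu^{(n+1)}-\mu^{(n)}|\le e^{-aL_n/3}.\tag{4.7}$$
The vector $\mu^{(n+1)}-\mu^{(n)}$ is supported in $S_n$.

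*Proof.* Drop the index $n$ where possible. The quantities $B$, $|S|$, $1/\eta$, $1/s$ and $e^{C\sigma^{-d}}$ are all $e^{o(L)}$. The $e^{-1.05aL}$-neighborhood of $D^{q+1}$ lies in $D^q$. The $e^{-2.1aL}$-neighborhood of $J(D^1)$ lies in $J(D^0)$.

*Fourier decay.* Expand $P=\sum_kP_{[k]}$ under the rotations $(z,\zeta)\mapsto(e^{i\phi}z,e^{-i\phi}\zeta)$. Then
$$P_{[k]}=z^{k_+}\zeta^{k_-}\hat P_k(J),$$
with $\hat P_k$ holomorphic on $J(D^0)$. To see this, use coordinates $(z_j,J_j)$ with $z_j\ne0$ if $k_j\ge0$, and $(\zeta_j,J_j)$ with $\zeta_j\ne0$ otherwise. The fibers of $J$ are products of annuli, and a rotation-invariant holomorphic function is constant on them.

Letting these coordinates approach their outer radii bounds $\hat P_k$, and gives
$$|P_{[k]}|\le e^{-3aL-\sigma|k|_w}\quad\text{on }D^1.$$
Write $P=\hat P_0(J)+P^{\le}+P^>$, splitting the nonzero $k$ at $|k|_w=N$. By (2.6), $|P^>|\le e^{-cL\log L}$ on $D^1$.

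*The change of variables.* Let $\Omega(J)=\lambda^{(n)}+\nabla\mathcal N(J)$. By (4.6), $|k\cdot\Omega|\ge\eta/2-Ns^{1/4}\ge\eta/4$ for $0<|k|_w\le N$. Set
$$\chi=\sum_{0<|k|_w\le N}\frac{iP_{[k]}}{k\cdot\Omega(J)},\qquad\text{so that}\qquad\{\lambda^{(n)}\cdot J+\mathcal N,\chi\}=-P^{\le}.$$
Here $\{f,\chi\}$ is the derivative of $f$ along the Hamiltonian flow $\Phi^t$ of $\chi$.

On $D^1$ we have $|\chi|,|P^\le|\le e^{-2.95aL}$. By Cauchy's estimates, on $D^2$ their first derivatives are at most $e^{-1.9aL}$ and their second derivatives are at most $2e^{-0.85aL}$. So $\Phi^t$ maps $D^3$ into $D^2$ for $|t|\le1$. The map $\Phi=\Phi^1$ satisfies $|\Phi-\mathrm{id}|\le e^{-1.9aL}$ and $\|D\Phi-\mathrm{Id}\|\le e^{-0.8aL}$.

Put $\mathcal N_{n+1}=\mathcal N_n+\hat P_0$. Taylor's formula gives
$$\mathcal H_n\circ\Psi_n\circ\Phi=\lambda^{(n)}\cdot J+\mathcal N_{n+1}+P^>+\int_0^1\{P-(1-t)P^\le,\chi\}\circ\Phi^t\,dt.$$
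The integral is at most $L^Ce^{-3.8aL}$. Adding the errors from (4.2) and (4.3) gives $|P_{n+1}|\le e^{-3.6aL}=e^{-3aL_{n+1}}$.

*The new point.* By (4.2), (4.4) and the contraction principle, there is a unique $\tilde Z$ within $e^{-cL^2}$ of $Z_n$ such that $\Psi_n(\tilde Z)=\Xi_{n+1}|_{S_n}$. Let $Z_{n+1}$ equal $\Phi^{-1}(\tilde Z)$ on $S_n$, and $\Xi_{n+1}$ on the new modes. The old actions move by at most $e^{-1.6aL}$, and $s_{n+1}\ll s_n$. So $D_{n+1}^0$ projects into $D_n^3$.

*Cumulative bounds.* Since it first appeared, coordinate $j$ of the point has moved by at most
$$\sum_{l:\,j\in S_l}e^{-1.8aL_l}\le2e^{-1.8a\max(L_0,w_j)}.\tag{4.8}$$
This preserves the bound on $Z_{n+1}$. The bound on $D\Psi_{n+1}$ follows from $\prod_l(1+e^{-0.8aL_l})\le3/2$.

On $J(D_l^1)$, Cauchy's estimates show that $\nabla(\mathcal N_{l+1}-\mathcal N_l)$ is bounded by $e^{-0.9aL_l}$ and has Lipschitz constant at most $e^{2aL_l}$. Since
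$$\sum_l\min(2e^{-0.9aL_l},\,re^{2aL_l})\le r^{1/4},$$
(4.6) persists. Finally, $|\mu^{(n+1)}-\mu^{(n)}|\le e^{-0.4aL}+e^{-0.9aL}\le e^{-aL/3}$. ∎

The construction is determined by the data and the weights. Changing the signs of eigenvectors does not change the frequencies. For real $\tau$ the construction preserves the real subspace $\zeta=\bar z$, and the frequencies are real.

Say that $v$ *reaches stage $n$* if, at $\tau=0$ and for every $l<n$,
$$|k\cdot\omega^{(l)}|\ge\eta_l\quad\text{for all }k\in\mathbb Z^{S_l}\text{ with }0<|k|_w\le N_l.\tag{4.9}$$

**Lemma 8.** If $v$ reaches stage $n$, then for every site $x$ the construction runs to stage $n$ for all $|\tau|<s_n$, and $\mu^{(n)}(\tau)$ is holomorphic on that disc.

*Proof.* We use induction. Every operation in Lemma 7 preserves joint holomorphy in $(\tau,Z)$. By (4.7) and Schwarz's lemma,
$$|\mu^{(n)}(\tau)-\mu^{(n)}(0)|\le\sum_{l<n}2e^{-aL_l/3}\frac{|\tau|}{s_{l+1}}\le|\tau|.$$
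So (4.9) at stage $n$ implies $|k\cdot\omega^{(n)}(\tau)|\ge\eta_n-2N_ns_n\ge\eta_n/2$, and Lemma 7 applies. ∎

### 4.3 Convergence

**Proposition 9.** If $v$ reaches every stage, then conclusions 1–3 of Theorem 1 hold.

*Proof.* Take $\tau=0$. For $\phi$ in the compact torus with one angle for each mode, let $\mathcal R_\phi(z,\zeta)=(e^{-i\phi}z,e^{i\phi}\zeta)$. Let $F_n(\phi)$ be $U_n$ applied to the $z$-component of $\Psi_n(\mathcal R_\phi Z_n)$.

By (4.2), (4.4) and (4.7), $\sup_\phi\|F_{n+1}-F_n\|_{\ell^2}\le e^{-cL_n}$. So $F_n$ converges uniformly to a continuous map $F$. Also $\omega^{(n)}$ converges coordinatewise to some $\omega$.

Put $u^{(n)}(t)=F_n(\omega^{(n)}t)$. By (4.4), (4.5) and Cauchy's estimate for $P_n$,
$$i\partial_tu^{(n)}=H_{\Lambda_M}u^{(n)}+\delta\Pi_n(|u^{(n)}|^{2p}u^{(n)})+O_{\ell^2}(e^{-cL_n}),\qquad u^{(n)}(0)=\Pi_nu_0.$$
Here $\Pi_n$ is the orthogonal projection onto the span of the $\psi_j^{(n)}$, $j\in S_n$.

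The function $u^{(n)}$ is supported in $\Lambda_M$ and is bounded by $L_n^Ce^{-a|y|}+e^{-cL_n^2}$. By (2.1) and (2.3), replacing $H_{\Lambda_M}$ by $H$ and $\Pi_n$ by the identity costs $O(e^{-cL_n})$. Gronwall's inequality gives $u^{(n)}(t)\to u(t)$ for each $t$. Thus $u(t)=F(\omega t)$, which is almost periodic.

The bound (4.8) controls both the motion of $Z_n$ and the $j$-th coordinates of $\Psi_n-\mathrm{id}$. Rotations preserve moduli. Hence, for every $t$,
$$\big||\langle\psi_j,u(t)\rangle|-|\langle\psi_j,u_0\rangle|\big|\le Ce^{-1.8a\max(L_0,w_j)}\le C|\delta|^{1/5}e^{-aw_j}.$$
This gives conclusion 3. It also gives $|\langle\psi_j,u(t)\rangle|\le Ce^{-aw_j}$. Summing against (2.1) gives conclusion 1. ∎

## 5. The probability of a resonance

**Proposition 10.** For small $\delta$ and every $n\ge0$, the probability that $v\in\mathcal G_K$ reaches stage $n$ but not stage $n+1$ is at most $\exp(-L_n^{3/4})$.

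*Proof.* Fix a large $R_0$, and take $\delta$ so small that $L_0\ge R_0$. Write $L=L_n$ and $\bar m=(2L)^{\beta/10}$.

*An approximation holomorphic on a larger disc.* Let $n'\le n$ be the least index with $L_{n'}\ge L^{1-2\beta}\log L$. Suppose $v$ reaches stage $n$. For a site $x$ and $k\in\mathbb Z^{S_n}$ with $0<|k|_w\le N_n$, put
$$f_{k,x}(\tau)=k\cdot\big(\lambda^{(n)}(\tau)+\mu^{(n')}(\tau)\big).$$
By (4.7),
$$|k\cdot\omega^{(n)}-f_{k,x}(0)|\le\eta_n.\tag{5.1}$$

The function $f_{k,x}$ is real on the real axis. It is holomorphic and bounded by $CN_n$ on the disc $|\tau|<\varrho:=\exp(-L^{1-2.5\beta})$. If $n'=0$, this holds because $\mu^{(0)}=0$. Otherwise $s_{n'}\ge\varrho$, since $(1-2\beta)(1-\beta)<1-2.5\beta$, and Lemma 8 applies.

*Transversality survives the nonlinear shift.* Given $k$, take $j_*,R,x,m$ from Proposition 5. Then $R\le2L$ and $m\le A^2=R^{\beta/10}\le\bar m$.

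For $j\in S_l$, the choice of $j_*$ gives $|k_j|\le|k_{j_*}|e^{\sqrt{2L_l}-\sqrt R}$. Apply Cauchy's estimate to each increment $\mu^{(l+1)}-\mu^{(l)}$ on its own disc $|\tau|<s_{l+1}$:
$$\big|[\tau^m]\,k\cdot\mu^{(n')}\big|\le|k_{j_*}|e^{-\sqrt R}\sum_lCL_l^d\,e^{\sqrt{2L_l}-aL_l/3+2mL_l^{1-\beta}}\le|k_{j_*}|e^{-\sqrt R+Cm^{1/\beta}}.$$
Since $m^{1/\beta}\le R^{1/10}$, this is at most $\frac12|k_{j_*}|e^{-A^2}$. Also $|k_{j_*}|\ge1$, because $k$ is a nonzero integer vector. So for some $x\in\Lambda_{4L}$ and $1\le m\le\bar m$,
$$|[\tau^m]f_{k,x}|\ge\tfrac12e^{-\bar m}.\tag{5.2}$$

*Integration in one variable.* Let $\mathcal F_x$ be the event that $v\in\mathcal G_K$ reaches stage $n$, and that some $(k,m)$ as above satisfies both (5.2) and $|k\cdot\omega^{(n)}|<\eta_n$. The events $\mathcal F_x$, $x\in\Lambda_{4L}$, cover the event in the proposition.

Fix $x$ and all potentials except $v_x$. Divide $[0,1]$ into intervals $Y$ of length at most $\exp(-L^{1-2.3\beta})$, using as few as possible. Within one $Y$, Lemma 6 identifies the sets $S_n$, with their weights, for all potentials in $\mathcal G_K$. So we may fix $(k,m)$ and consider the set $\mathcal E\subset Y$ of points that lie in $\mathcal F_x$ on account of this pair.

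If $\mathcal E$ is nonempty, take one of its points as the origin $\tau=0$, and let $f=f_{k,x}$. By Lemma 6, the construction at any other point of $\mathcal E$ coincides, through stage $n'$, with the continued one, and so do the eigenvalues $\lambda^{(n)}$. Hence (5.1) gives $|f|\le2\eta_n$ on $\mathcal E$.

By Cauchy's estimate, the derivative of $f^{(m)}/m!$ on $Y$ is at most
$$C(m+1)N_n(2/\varrho)^{m+1}\le\exp(CL^{1-2.4\beta}).$$
So (5.2) gives $|f^{(m)}|/m!\ge\frac14e^{-\bar m}$ throughout $Y$.

If $|\mathcal E|>0$, choose $m+1$ points of $\mathcal E$ at mutual distance at least $|\mathcal E|/(2m)$. The divided difference of $f$ at these points equals $f^{(m)}/m!$ at some point of $Y$. Its modulus is at most $2(m+1)\eta_n(2m/|\mathcal E|)^m$. Therefore
$$|\mathcal E|\le Cm(\eta_ne^{\bar m})^{1/m}\le\exp(-cL^{1-2.1\beta}).$$

There are at most $2\exp(L^{1-2.3\beta})$ intervals $Y$, and polynomially many pairs $(x,m)$. Since $d/(d+1)\le1-5\beta$, (2.6) bounds the number of vectors $k$ by $\exp(L^{1-4\beta})$. Summing and using Fubini, the probability is at most $\exp(-L^{1-2.2\beta})\le\exp(-L^{3/4})$. ∎

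**Proof of Theorem 1.** By Proposition 10, the probability that $v\in\mathcal G_K$ fails to reach some stage is at most
$$\sum_{n\ge0}e^{-L_n^{3/4}}\le\exp\big(-\sqrt{\log(1/|\delta|)}\big)$$
for $|\delta|<\delta_K$. All estimates are uniform in $u_0$. For every other $v\in\mathcal G_K$, Proposition 9 applies. ∎

**Proof of Corollary 2.** Let $\varphi_v(r)$ be the probability of failure over $(u_0,\delta)$ for the potential $v$. Theorem 1 and Fubini give
$$\sum_n\mathbb E\big[1_{\mathcal G_K}\varphi_v(2^{-n})\big]<\infty.$$
So $\varphi_v(2^{-n})\to0$ for almost every $v\in\mathcal G_K$. For $2^{-n-1}\le r\le2^{-n}$ we have $\varphi_v(r)\le2\varphi_v(2^{-n})$. Since $\bigcup_K\mathcal G_K$ has probability one, the corollary follows. ∎
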